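# Invariant potentials and optimal dimension bounds for lattices acting on Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice in a simple Lie group $G$ of real rank at least two, acting holomorphically on a compact Kähler manifold $X$. We show that the universal affine bundle of Filip and Tosatti has an equivariant section over the unbounded part of $H^{1,1}(X)$. We deduce that the first dynamical degrees of the elements of $\Gamma$ are computed by representations of $G$ of dimension at most $\dim X$. This gives the optimal dimension bounds in the Kähler case of Zimmer's conjecture, for every such $G$.

**Contents.** 1. Introduction. 2. Invariant potentials. 3. From potentials to representations. 4. Examples and applications.

## 1. Introduction

Two numbers attached to a simple Lie group $G$ govern the obvious holomorphic actions of its lattices. The first is the least dimension $v_{\mathbb C}(G)$ of a flag variety of the Dynkin type of $G$, and every lattice acts on such a variety. The second is the least dimension $n_{\mathbb C}(G)$ of a nontrivial complex representation of the Lie algebra $\mathfrak g$, and suitable lattices act with positive entropy on tori of that dimension. The holomorphic form of Zimmer's conjecture predicts that these examples are the smallest ones (compare [BFH2, Conjecture 1.2], and see [Fi, §6] for Zimmer's question on holomorphic actions).

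For compact Kähler manifolds, the known bounds are in terms of the real rank $r$. Cantat [Ca] proved that an infinite action needs $\dim X\ge r$. Cantat and Zeghib [CZ1, CZ2] classified the actions with $\dim X\le r+1$, and in particular an infinite action on cohomology needs $\dim X\geq r+1$. This is optimal for $\mathrm{SL}_m(\mathbb R)$ and $\mathrm{SL}_m(\mathbb C)$, but far from the prediction for most other groups:

| $G$ | $r+1$ | $v_{\mathbb C}(G)$ | $n_{\mathbb C}(G)$ |
|---|---|---|---|
| $\mathrm{SL}_m(\mathbb H)$ | $m$ | $2m-1$ | $2m$ |
| $\mathrm{Sp}_{2m}(\mathbb R)$ | $m+1$ | $2m-1$ | $2m$ |
| $\mathrm{SU}(p,q)$, $p\le q$ | $p+1$ | $p+q-1$ | $p+q$ |
| $\mathrm{Spin}(p,q)$, $p\le q$, $p+q\ge7$ | $p+1$ | $p+q-2$ | $p+q$ |
| $E_{6}^{-26}$ | $3$ | $16$ | $27$ |
| split $E_{8}$ | $9$ | $57$ | $248$ |

Birational actions of lattices with the congruence subgroup property are treated in [CX]. For smooth actions, see [BFH1, BFH2, Zh, ABZ, BL] and the recent preprint [GT]. In the smooth form of the conjecture, the smallest representation gives the threshold only when a volume form is preserved.

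In this note we prove the predicted bounds. Throughout, $G$ is the group of real points of an algebraically simply connected group that is almost simple over $\mathbb R$. The lattice $\Gamma\subset G$ acts by biholomorphisms on a connected compact Kähler manifold $X$ of dimension $n$. We work under one of two hypotheses:

- **(A)** $G$ has real rank at least $2$.
- **(B)** $G$ is $\mathrm{Sp}(m,1)$ with $m\ge2$, or $F_4^{-20}$. The lattice $\Gamma$ is cocompact and preserves a probability measure $\mu$ of full support on $X$.

Write $\operatorname{sr}$ for the spectral radius, and let $\lambda_1(\gamma)=\operatorname{sr}(\gamma^*|H^{1,1}(X;\mathbb R))$ be the first dynamical degree. Our main result holds in every dimension.

**Theorem 1.1 (Dynamical degrees).** *Assume (A) or (B). There are an integer $k\le n$ and finitely many representations $\pi_1,\dots,\pi_s\colon G\to \mathrm{SL}_k(\mathbb C)$ such that*
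$$\lambda_1(\gamma)=\max_i\ \operatorname{sr}(\pi_i(\gamma))^2\qquad\text{for all }\gamma\in\Gamma.$$

**Corollary 1.2 (Zimmer's conjecture for Kähler manifolds).** *Assume (A), and suppose that $\Gamma$ has infinite image in $\mathrm{Aut}(X)$.*

1. *If $n<n_{\mathbb C}(G)$, then a finite index subgroup of $\Gamma$ acts through a complex semisimple subgroup of $\mathrm{Aut}^0(X)$, whose simple factors have the Dynkin type of $G$.*
2. *We have $n\ge v_{\mathbb C}(G)$. If equality holds, then $X$ is a flag variety of that type.*
3. *If $K_X$ is pseudoeffective, then $n\ge n_{\mathbb C}(G)$.*

*Part (3) also holds for cocompact lattices in $\mathrm{Sp}(m,1)$, $m\geq2$, and in $F_4^{-20}$, where $n_{\mathbb C}(G)$ is $2m+2$ and $26$ respectively.*

For every $G$ as in (A), both bounds are attained; see §4.2.

The starting point is the idea of Filip and Tosatti [FT2] to collect the potentials of all $(1,1)$-classes in one natural affine bundle, by means of a probability measure. Under (A) there may be no invariant measure, so we let the measure vary. Theorem 2.1.5 gives an equivariant section of the resulting bundle, and hence a family of positive currents that is both equivariant and linear in the cohomology class. In §3 we smooth these currents and show that their complex Hessians, which are matrices of size at most $n$, carry a representation of $G$.

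Several steps adapt earlier arguments. Lemma 2.2.2 is a version of the construction of Green currents [DS2]. Solving an equation along one diagonal element and extending the solution along the walls of Weyl chambers is the method used for semiconjugacies in [MQ, BRW]. Those papers assume hyperbolicity, which Lemma 2.2.3 lets us avoid. The algebraic part of that lemma is the usual argument for integrable modules [Ka, Ch. 3]. Our use of the Hodge index theorem follows [DS1], and invariant cones are central in [CZ2]. On surfaces, related equivariant objects are the canonical currents of [FT1] and the canonical vector heights studied in [CD].

**Remark 1.3 (Scope and questions).**

1. We do not classify the actions in dimension $n_{\mathbb C}(G)$. Are those with positive entropy always Kummer examples, as in [CZ2]?
2. The bound $n_{\mathbb C}(G)$ is optimal for the group $G$, but need not be optimal for a given lattice.
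3. Does a single representation suffice in Theorem 1.1, and does it also compute the higher dynamical degrees?
4. When a smooth volume form is preserved, Corollary 1.2 may overlap with work on smooth volume-preserving actions. We use none of that work.

## 2. Invariant potentials

### 2.1. Construction and properties

**2.1.1. Facts about lattices.** We use the following known results.

- **(F1)** The group $\Gamma$ has property (T). So it is finitely generated, and its finite index subgroups have finite abelianization.
- **(F2)** Every finite-dimensional real representation of $\Gamma$ has the form $\gamma\mapsto\tau(\gamma)c(\gamma)$. Here $\tau$ is a representation of $G$, and $c$ is a bounded representation of $\Gamma$ that commutes with $\tau(G)$. This is the superrigidity theorem of Margulis, Corlette and Gromov–Schoen, in the form of [FH, Theorem 3.7].
- **(F3)** Assume (A), and fix a left-invariant Riemannian distance $d$ on $G$. The word length on $\Gamma$ satisfies $|\gamma|\le C(1+d(e,\gamma))$ [LMR], and $D(g):=d(g,\Gamma)$ is integrable on $\Gamma\backslash G$ [Sh, §2].
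- **(F4)** Assume (B). Then $H^1(\Gamma,U\otimes\mathcal H)=0$ for every finite-dimensional representation $U$ and every unitary representation $\mathcal H$ [FH, Theorem 1.2].

Given a representation $V$ as in (F2), we fix a Euclidean norm invariant under $c(\Gamma)$. Write $V=V^b\oplus V^u$, where $V^b$ is the space of $\tau(G)$-fixed vectors and $V^u$ is the sum of the nontrivial irreducible $G$-submodules. Both summands are $\Gamma$-invariant.

**Lemma 2.1.2 (Bounded vectors).** *A vector has bounded $\Gamma$-orbit if and only if it lies in $V^b$. On every nonzero quotient of the $\Gamma$-module $V^u$, some $\gamma$ has an eigenvalue of modulus greater than $1$.*

*Proof.* The vectors with bounded orbit form a $\tau(\Gamma)$-invariant subspace, on which $\tau(\Gamma)$ preserves an inner product. By Borel density, $\tau(G)$ preserves this subspace and this inner product. Since $G$ is simple and noncompact, it acts trivially there. The converse is clear.

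If the second claim fails, then $V^u\otimes\mathbb C$ has an irreducible quotient with bounded traces. By Burnside's theorem this quotient is a bounded representation. Dualizing gives a nonzero vector with bounded orbit in $(V^u)^\vee$, which contradicts the first claim. ∎

**2.1.3. Currents with continuous potentials.** From now on $V=H^{1,1}(X;\mathbb R)$, and $\Gamma$ acts on classes and currents by pushforward. Choose a linear map $\sigma$ that assigns a smooth closed representative to each class. Let $\mathcal Z$ be the space of currents $\sigma(\alpha)+dd^cu$ with $u\in C^0(X)$, with the norm $|\alpha|+\operatorname{osc}u$. It is a separable Banach space on which $\Gamma$ acts by bounded operators. We have an exact sequence of $\Gamma$-modules
$$0\to B\to\mathcal Z\xrightarrow{\ p\ }V\to0,\qquad B:=C^0(X)/\mathbb R,$$
and the action on $B$ is isometric.

**2.1.4. The affine bundle.** Let $\nu$ be a probability measure and $x\in X$. The fiber $E_\nu(x)$ of [FT2] consists of the currents $R$ with $dd^cR=\delta_x-\nu$, modulo those that annihilate all closed $(1,1)$-forms. Equivalently, it is the set of linear functionals $e$ on $\mathcal Z$ such that
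$$e(dd^cu)=u(x)-\int_X u\,d\nu .$$
This is an affine space over $V^\vee$, and $\gamma$ maps $E_\nu(x)$ to $E_{\gamma_*\nu}(\gamma x)$.

Restricting the functionals to $p^{-1}(V^u)$ gives a quotient bundle $E^u$, affine over $(V^u)^\vee$, whose base is the space of pairs $(x,\nu)$. A linear section $L\colon V^u\to\mathcal Z$ of $p$ determines a section of $E^u$: take in each fiber the unique functional that vanishes on $L(V^u)$. This section is equivariant exactly when $L$ is.

**Theorem 2.1.5 (Invariant potentials).** *Assume (A) or (B), and suppose $V^u\neq0$. There is a linear section $L\colon V^u\to\mathcal Z$ of $p$ with the following properties.*

**Equivariance.** *We have $L(\gamma\alpha)=\gamma L(\alpha)$ for all $\gamma\in\Gamma$ and $\alpha\in V^u$.*

**Uniqueness.** *There is no other equivariant linear section over $V^u$.*

**Positivity.** *Let $\mathcal C:=\{\alpha\in V^u: L(\alpha)\ge0\}$, and let $\Pi$ be its linear span. Then $\Pi\ne0$, and every $\gamma\in\Gamma$ has the same spectral radius on $\Pi$ as on $V$.*

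### 2.2. Proofs of the properties

We assume (A) until the end of §2.2.4.

**2.2.1. Lifts.** Let $W\subset V$ be a $c(\Gamma)$-invariant subspace. A *lift over $W$* is a measurable map $F\colon G\to\operatorname{Hom}(W,\mathcal Z)$, defined up to null sets, such that
$$pF(g)=\tau(g)|_W,\qquad F(\gamma g)\,c(\gamma)=\gamma F(g)\quad\text{for }\gamma\in\Gamma .$$
The stabilizer of $W$ in $G$ acts on lifts by $(h*F)(g):=F(gh)\tau(h)^{-1}$.

The difference of two lifts takes values in $\operatorname{Hom}(W,B)$. Since $\Gamma$ acts isometrically on $B$, the function $\delta(F,F')(g):=\|F(g)-F'(g)\|$ descends to $\Gamma\backslash G$.

**Lemma 2.2.2 (Lifts along a contraction).** *Suppose that $\tau(a)$ acts on $W$ by a scalar $\theta\in(0,1)$. There is a unique lift over $W$ fixed by $a$. It is also fixed by every $h\in G$ that commutes with $a$ and preserves $W$.*

*Proof.* For any two lifts we have
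$$\delta(a^{-j}*F,\ a^{-j}*F')(g)=\theta^j\,\delta(F,F')(ga^{-j}).\tag{2.1}$$
Right translation by $a$ preserves the finite measure on $\Gamma\backslash G$, so (2.1) gives uniqueness. The last assertion follows, because $h*F$ is again fixed by $a$.

For existence, choose a measurable map $g\mapsto\gamma_g\in\Gamma$ with $d(g,\gamma_g)=D(g)$ and $\gamma_{\gamma g}=\gamma\gamma_g$. Then
$$F_0(g)w:=\gamma_g\,\sigma\big(\gamma_g^{-1}\tau(g)w\big)$$
defines a lift. Put $s:=\gamma_g^{-1}\gamma_{ga^{-1}}$ and $v:=\gamma_g^{-1}\tau(g)w$. Then
$$(a^{-1}*F_0-F_0)(g)\,w=\gamma_g\big(s\,\sigma(s^{-1}v)-\sigma(v)\big).$$
The term in parentheses lies in $B$, so $\gamma_g$ does not change its norm, which is at most $Ce^{C|s|}|v|$. Moreover $|v|\le Ce^{CD(g)}|w|$, and $|s|\le C(1+D(g)+D(ga^{-1}))$ by (F3).

Hence $\log^+\delta(a^{-1}*F_0,F_0)$ is integrable. By the Borel–Cantelli lemma, its values at $ga^{-j}$ are $o(j)$ for almost every $g$. By (2.1), the lifts $a^{-j}*F_0$ converge almost everywhere, and the limit is fixed by $a$. ∎

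**Lemma 2.2.3 (Separately polynomial maps).** *Let $Y_1,\dots,Y_m$ be nilpotent elements that generate $\mathfrak g$, and let $N\geq 1$. Let $f\colon G\to\mathcal Z$ be measurable. Suppose that for each $i$ and each $t\in\mathbb R$,*
$$\sum_{j=0}^N(-1)^j\binom Nj f\big(g\exp(jtY_i)\big)=0\quad\text{for almost every }g.\tag{2.2}$$
*Then, outside a null set, $f$ takes values in a finite-dimensional subspace.*

*Proof.* **Step 1: $f$ is locally essentially bounded.** The groups $\exp(\mathbb RY_i)$ generate $G$. By Sard's theorem, some product map
$$\Psi(t_1,\dots,t_M)=\exp(t_1Y_{i_1})\cdots\exp(t_MY_{i_M})$$
is a submersion at some point. Being real analytic, it is a submersion almost everywhere.

Solve (2.2) for its term $j=0$, and iterate $M$ times. By Fubini's theorem, for almost every $g$ and almost every $t\in[0,1]^M$,
$$f(g)=\sum_{J\in\{1,\dots,N\}^M}b_J\,f\big(g\Psi(j_1t_1,\dots,j_Mt_M)\big),$$
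with constant coefficients $b_J$. For each $J$, the image $\nu_J$ of Lebesgue measure under $t\mapsto\Psi(j_1t_1,\dots,j_Mt_M)$ is absolutely continuous and compactly supported.

Let $K\subset G$ be compact. On any compact set, the Haar measure of $\{\|f\|>T\}$ tends to $0$ as $T\to\infty$. So for $T$ large we have $\nu_J\{h:\|f(gh)\|>T\}<N^{-M}$ for all $g\in K$ and all $J$. For almost every $g\in K$ we can therefore choose $t$ so that the identity holds and all $N^M$ values of $f$ in it have norm at most $T$. This bounds $f$ on $K$.

**Step 2: the module $\mathcal M:=U(\mathfrak g)/\sum_iU(\mathfrak g)Y_i^N$ is finite-dimensional.** Let $\mathcal N$ be the set of nilpotent elements of $\mathfrak g$ that act locally nilpotently on $\mathcal M$. It contains each $Y_i$, since $Y_i^N$ kills the generator and $\operatorname{ad}Y_i$ is locally nilpotent on $U(\mathfrak g)$.

If $Y,Y'\in\mathcal N$, then $e^{t\operatorname{ad}Y}Y'$ acts on $\mathcal M$ as $e^{tY}Y'e^{-tY}$, so it lies in $\mathcal N$. Thus the span of $\mathcal N$ is a subalgebra, and it equals $\mathfrak g$. Choose a basis of $\mathfrak g$ inside $\mathcal N$. The Poincaré–Birkhoff–Witt theorem then shows that $\dim\mathcal M<\infty$.

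**Step 3: conclusion.** View $\mathfrak g$ as left-invariant vector fields, and let $\mathcal F$ be the space of smooth functions $\phi$ with $Y_i^N\phi=0$ for all $i$. For $\phi\in\mathcal F$, the $\mathcal M^\vee$-valued function $g\mapsto(u\mapsto u\phi(g))$ solves a linear differential equation along each one-parameter subgroup. It is therefore determined by its value at $e$, and $\dim\mathcal F\le\dim\mathcal M$.

Let $\ell$ be a continuous functional on $\mathcal Z$. By Step 1, $\ell\circ f$ is locally integrable. Its left convolutions with test functions are smooth and satisfy (2.2), so they lie in $\mathcal F$. Passing to the limit gives $\ell\circ f\in\mathcal F$.

Take a basis $\phi_j$ of $\mathcal F$ and test functions $\psi_j$ dual to it, and put $z_j:=\int\psi_jf\in\mathcal Z$. Every $\ell$ annihilates $f-\sum\phi_jz_j$ almost everywhere. Since $\mathcal Z$ is separable, $f=\sum\phi_jz_j$ almost everywhere. ∎

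**2.2.4. Equivariance in higher rank.** Let $\mathfrak a\subset\mathfrak g$ be a maximal split abelian subalgebra, and let $V_\chi$ be the weight spaces of $\tau$. They are $c(\Gamma)$-invariant. Fix a weight $\chi\ne0$. By Lemma 2.2.2 there is a lift $F_\chi$ over $V_\chi$ fixed by all of $\exp\mathfrak a$. It is the only lift fixed by any given element of $\exp\mathfrak a$ that contracts $V_\chi$.

Let $\beta$ be a restricted root that is not proportional to $\chi$, and let $Y\in\mathfrak g_\beta$. Choose $H\in\mathfrak a$ with $\beta(H)=0$ and $\chi(H)<0$. Then $a=\exp H$ acts by the scalar $e^{\chi(H)}$ on
$$W:=\bigoplus_{j\ge0}V_{\chi+j\beta}.$$
The $a$-fixed lift $F$ over $W$ restricts to $F_\chi$. It is also fixed by $\exp(tY)$, which commutes with $a$ and preserves $W$. So for $w\in V_\chi$, each $t$, and almost every $g$,
$$F_\chi(g\exp(tY))\,w=F(g)\,\tau(\exp(tY))\,w .$$
The right side is a polynomial in $t$ of degree less than $N:=\dim V$. Hence $f(g):=F_\chi(g)w$ satisfies (2.2) in the direction $Y$.

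These root spaces $\mathfrak g_\beta$ generate $\mathfrak g$. Indeed, let $\beta_0$ be a root proportional to $\chi$. The root system is irreducible of rank at least $2$, so some root $\beta$ is neither proportional nor orthogonal to $\beta_0$. The reflection in $\beta$ is realized in the group generated by $\exp\mathfrak g_{\pm\beta}$, and it moves $\beta_0$ to a root not proportional to $\chi$. So the subalgebra in question contains every root space. The root spaces generate a nonzero ideal, which is $\mathfrak g$.

By Lemma 2.2.3, there is a smallest finite-dimensional subspace $Z\subset\mathcal Z$ that contains $F_\chi(g)V_\chi$ for all $\chi\neq0$ and almost every $g$. By the definition of a lift, $Z$ is $\Gamma$-invariant and $p(Z)=V^u$.

Now apply (F2) and Lemma 2.1.2 to $Z=Z^b\oplus Z^u$. The kernel $Z\cap B$ has bounded orbits, so it lies in $Z^b$. The image $p(Z^b)\subset V^u$ has bounded orbits, so it vanishes. Therefore $p\colon Z^u\to V^u$ is an isomorphism, and we let $L$ be its inverse.

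**2.2.5. Equivariance in rank one.** Assume (B). Since $\mu$ has full support, $B$ embeds in the unitary representation $B_2:=L^2(\mu)/\mathbb R$. The action on $\mathcal Z$ extends to $\mathcal Z_2:=\sigma(V)\oplus B_2$. By (F4), the cocycle $\gamma\mapsto\gamma\sigma\gamma^{-1}-\sigma$ is a coboundary in $\operatorname{Hom}(V^u,B_2)$. So there is an equivariant section $L\colon V^u\to\mathcal Z_2$. In the terms of §2.1.4, it gives a measurable equivariant section of $E^u$ over $X\times\{\mu\}$. We must show that $L$ takes values in $\mathcal Z$.

Suppose that $\gamma^j\alpha\to0$ exponentially, and put $z_j:=\gamma^{-j}\sigma(\gamma^j\alpha)$. The difference $z_{j+1}-z_j$ has norm $O(|\gamma^j\alpha|)$ in $B$, and $L(\alpha)-z_j$ has norm $O(|\gamma^j\alpha|)$ in $B_2$. Thus $L(\alpha)=\lim z_j\in\mathcal Z$.

The $\Gamma$-submodule $L^{-1}(\mathcal Z)$ therefore contains the contracting subspace of every element of $\Gamma$. On the quotient of $V^u$ by this submodule, all eigenvalues have modulus $1$. By Lemma 2.1.2 the quotient is zero.

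**2.2.6. Uniqueness.** The difference of two equivariant sections is an equivariant map $V^u\to B$. Its image is a bounded quotient of $V^u$, which vanishes by Lemma 2.1.2.

**2.2.7. Positivity.** Let $\gamma$ have spectral radius $\rho>1$ on $V$. Such elements exist by Lemma 2.1.2. Let $V(\rho)\subset V^u$ be the sum of the generalized eigenspaces of modulus $\rho$. The Kähler cone is open, so there is a Kähler form $\kappa$ whose class has a nonzero component in $V(\rho)$.

Write $\kappa=L(\alpha)+S$ with $\alpha\in V^u$ and $p(S)\in V^b$. The classes $\gamma^jp(S)$ are bounded and the action on $B$ is isometric, so $\|\gamma^jS\|=O(j)$. On the other hand, $t_j:=|\gamma^j\alpha|$ grows exponentially. Every limit point $\xi$ of $\gamma^j\alpha/t_j$ is a unit vector in $V(\rho)$, and along a subsequence
$$L(\xi)=\lim t_j^{-1}\gamma^j\kappa\ \ge0 .$$
Hence $\Pi\cap V(\rho)\ne0$, and $\gamma$ has spectral radius $\rho$ on $\Pi$.

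By (F1), every element has determinant $\pm1$ on both $V$ and $\Pi$. This covers the elements of spectral radius $1$ and completes the proof of Theorem 2.1.5. ∎

## 3. From potentials to representations

### 3.1. Determinants and their properties

**3.1.1. Setup.** We assume $V^u\neq0$ and keep the notation of Theorem 2.1.5. The cone $\mathcal C$ is closed, convex and $\Gamma$-invariant, and it contains no line. Fix a class $\omega$ in the interior of $\mathcal C\subset\Pi$, and a Kähler form $\kappa$, whose class we also denote by $\kappa$. The symbol $\asymp$ means equality up to uniform positive factors. For every $\alpha$ in the unit ball of $\Pi$ we have $C\omega\pm\alpha\in\mathcal C$, so
$$\|\gamma|_\Pi\|\asymp|\gamma\omega|\qquad(\gamma\in\Gamma).\tag{3.1}$$

For $\alpha\in\mathcal C$ the current $L(\alpha)$ is positive with continuous potentials, so $\alpha$ is nef [De]. Products of such currents are defined, are positive, and represent the cup products. They are continuous under uniform convergence of the potentials [BT].

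We will use the Hodge index theorem in the following form [DN]: if $\Omega$ is a product of $n-2$ nef classes, then the form $q(x,y)=x\cdot y\cdot\Omega$ on $V$ has at most one positive eigenvalue.

Let $k$ be the largest integer such that $\omega^k\kappa^{n-k}>0$. Then $1\le k\le n$. Define
$$P(\alpha):=\alpha^k\kappa^{n-k}\qquad(\alpha\in\Pi).$$

**Lemma 3.1.2 (The volume polynomial).** *The polynomial $P$ is $\Gamma$-invariant. For every nonzero $\xi\in\mathcal C$ we have $\xi\,\omega^{k-1}\kappa^{n-k}>0$.*

Let $\mathcal Q$ be the set of linear maps $Q\colon\Pi\to\mathrm{Herm}_k$ such that $Q(\omega)=I$ and $Q(\alpha)\ge0$ for all $\alpha\in\mathcal C$. It is compact, because $-CI\le Q(\alpha)\le CI$ on the unit ball of $\Pi$.

**Proposition 3.1.3 (Comparison with determinants).** *There are $Q_1,\dots,Q_s\in\mathcal Q$ such that $P(\alpha)\asymp\sum_i\det Q_i(\alpha)$ for $\alpha\in\mathcal C$.*

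**Proposition 3.1.4 (Linearization).** *Let $Q\in\mathcal Q$, and suppose that $\det Q(\gamma\omega)$ is bounded for $\gamma\in\Gamma$. Then there is a representation $\pi\colon G\to\mathrm{SL}_k(\mathbb C)$ such that $\operatorname{tr}Q(\gamma\omega)\asymp\|\pi(\gamma)\|^2$ for $\gamma\in\Gamma$.*

### 3.2. Proofs

**3.2.1. Proof of Lemma 3.1.2.** Invariance is clear when $k=n$, so suppose $k<n$. For $\alpha_i$ in the interior of $\mathcal C$ and Kähler classes $\kappa_j$, the number
$$I:=\alpha_1\cdots\alpha_k\,\kappa_1\cdots\kappa_{n-k}$$
is positive, by comparison with $\omega^k\kappa^{n-k}$. The same comparison and multilinearity show that any product of $k+1$ classes in $\Pi$ and $n-k-1$ Kähler classes vanishes.

Thus $\Pi$ is totally isotropic for the form $q$ defined by $\Omega=\alpha_2\cdots\alpha_k\,\kappa_2\cdots\kappa_{n-k}$. By the Hodge index theorem, the pairing $q\colon\Pi\times V\to\mathbb R$ has rank at most $1$. So the mixed derivatives of $\log I$ in $\alpha_1$ and $\kappa_1$ vanish. By symmetry the same holds for each pair $\alpha_i,\kappa_j$. The domain is convex, so $I$ is a function of the $\alpha_i$ times a function of the $\kappa_j$. It follows that
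$$P(\gamma\alpha)=\alpha^k(\gamma^{-1}\kappa)^{n-k}=\vartheta(\gamma)P(\alpha)$$
for a homomorphism $\vartheta\colon\Gamma\to\mathbb R_{>0}$. By (F1), $\vartheta$ is trivial.

For the second claim, note that $\xi\kappa^{n-1}>0$. Let $j\le k-1$ be maximal with $\xi\omega^j\kappa^{n-j-1}>0$, and suppose that $j\le k-2$. For $\Omega=\omega^j\kappa^{n-j-2}$ we have
$$q(\omega,\omega)>0,\qquad q(\xi,\omega)=0,\qquad q(\xi,\xi)\ge0 .$$
By the Hodge index theorem, $\xi$ lies in the kernel of $q$. This contradicts $q(\xi,\kappa)>0$. ∎

**3.2.2. Proof of Proposition 3.1.3.** Take a finite partition of unity by smooth functions supported in coordinate balls. For a member $\phi$ of the partition and a set $J$ of $k$ coordinates in its ball, put
$$R_{\phi,J}(\alpha):=\int\phi\,L(\alpha)^k\wedge\bigwedge_{j\notin J}\sqrt{-1}\,dz_j\wedge d\bar z_j\qquad(\alpha\in\mathcal C).$$
On the support of $\phi$, the form $\kappa$ is comparable with the Euclidean Kähler form. Hence $P\asymp\sum_{\phi,J}R_{\phi,J}$ on $\mathcal C$.

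Let $\mathcal K$ be the convex cone generated by the polynomials $\det Q$ with $Q\in\mathcal Q$. Its elements are finite nonnegative combinations of these. The generators form a compact set in a finite-dimensional space and all equal $1$ at $\omega$, so $\mathcal K$ is closed. It suffices to prove that each $R_{\phi,J}$ lies in $\mathcal K$.

In the ball, write $L(\alpha)=dd^cu_\alpha$ with $u_\alpha$ continuous and linear in $\alpha$. Let $u_{\alpha,\varepsilon}$ be its convolution with a standard mollifier. Let $M_{\varepsilon,z}(\alpha)$ be the $J\times J$ block of the complex Hessian of $u_{\alpha,\varepsilon}$ at $z$. This matrix is linear in $\alpha$, and it is semipositive for $\alpha\in\mathcal C$. By [BT], up to a positive dimensional constant,
$$R_{\phi,J}(\alpha)=\lim_{\varepsilon\to0}\int\phi(z)\det M_{\varepsilon,z}(\alpha)\,dz\qquad(\alpha\in\mathcal C).$$

Fix $\varepsilon$ and $z$, and write $M=M_{\varepsilon,z}$. If $M(\omega)$ is singular, then $\det M$ vanishes on $\mathcal C$, because $0\le M(\alpha)\le C_\alpha M(\omega)$. Otherwise
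$$Q:=M(\omega)^{-1/2}\,M\,M(\omega)^{-1/2}$$
lies in $\mathcal Q$, and $\det M=\det M(\omega)\cdot\det Q$. In both cases $\det M\in\mathcal K$. The integrals above therefore lie in $\mathcal K$, and so does their limit. ∎

**3.2.3. Proof of Proposition 3.1.4.** Apply (F2) to $\Pi$, and write $\gamma=\tau(\gamma)c(\gamma)$ on this space. Regard $H:=\mathrm{SL}_k(\mathbb C)$ as a real algebraic group. It acts on $\mathcal E:=\operatorname{Hom}(\Pi,\mathrm{Herm}_k)$ by $h\cdot Q'=hQ'h^*$, and this action commutes with precomposition by $\mathrm{GL}(\Pi)$.

**Step 1: invariant polynomials are constant along the $G$-orbit of $Q$.** For $\gamma\in\Gamma$, the class $\gamma\omega$ is interior to $\mathcal C$, so $S:=Q(\gamma\omega)$ is positive definite. Put $t:=(\det S)^{1/k}$ and $h:=t^{1/2}S^{-1/2}\in H$. Then $h\cdot(Q\circ\gamma)\in t\,\mathcal Q$, and $t$ is bounded by hypothesis. So every $H$-invariant polynomial $f$ on $\mathcal E$ is bounded on the set $\{Q\circ\gamma:\gamma\in\Gamma\}$.

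Let $\mathcal I_d$ be the space of $H$-invariant polynomials of degree at most $d$. We have shown that evaluation at $Q$ is a vector of $\mathcal I_d^\vee$ with bounded $\Gamma$-orbit. By Lemma 2.1.2 it is fixed by $G$. Thus
$$f(Q\circ\tau(g))=f(Q)\qquad\text{for all }g\in G\text{ and all }H\text{-invariant }f.\tag{3.2}$$

**Step 2: construction of $\pi$.** Choose $Q_0$ in the closure of $H\cdot Q$ whose $H$-orbit is closed; any orbit of minimal dimension in the closure will do. Then $Q_0$ is semipositive on $\mathcal C$, and $\det Q_0=\det Q$ as polynomials on $\Pi$. Moving $Q_0$ within its orbit, we arrange that $Q_0(\omega)=I$.

For a real reductive group, a real vector with closed real orbit also has closed complex orbit [Bi, §5]. So $H_{\mathbb C}\cdot Q_0$ is closed in $\mathcal E_{\mathbb C}$. By geometric invariant theory, it is the only closed orbit in the set where all invariant polynomials take the same values as at $Q$. By (3.2), $G$ preserves this set. Hence $G$ preserves $H_{\mathbb C}\cdot Q_0$.

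Differentiating, we find for every $Y\in\mathfrak g$ that
$$Q_0\circ d\tau(Y)\ \in\ (\mathfrak h_{\mathbb C}\cdot Q_0)\cap\mathcal E=\mathfrak h\cdot Q_0 .$$
So the Lie algebra of the closed subgroup
$$\{(g,h)\in G\times H:\ Q_0\circ\tau(g)=h\cdot Q_0\}$$
surjects onto $\mathfrak g$. By Levi's theorem this surjection has a section. Since $G$ is algebraically simply connected, the section integrates to a representation $\pi\colon G\to\mathrm{SL}_k(\mathbb C)$ with
$$Q_0(\tau(g)\alpha)=\pi(g)\,Q_0(\alpha)\,\pi(g)^*.\tag{3.3}$$

**Step 3: the estimate.** The trace of $Q(\alpha)$ is the coefficient of $t$ in $\det Q(\omega+t\alpha)$. So $\operatorname{tr}Q=\operatorname{tr}Q_0$, and (3.3) gives
$$\operatorname{tr}Q(\gamma\omega)=\operatorname{tr}\big(\pi(\gamma)\,Q_0(c(\gamma)\omega)\,\pi(\gamma)^*\big).$$
It remains to show that $Q_0(c\,\omega)$ is positive definite for every $c$ in the compact closure of $c(\Gamma)$.

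By (3.3), each $Q_0\circ c(\gamma)$ is semipositive on $\mathcal C$. By continuity, so is $Q_0\circ c$. Since $\omega$ is interior to $\mathcal C$, a null vector of $Q_0(c\,\omega)$ would be killed by all of $Q_0(c\,\Pi)$. This is impossible, because $Q_0(c\,\Pi)=Q_0(\Pi)$ contains $I$. ∎

**3.2.4. Proof of Theorem 1.1.** If $V^u=0$, then $\lambda_1\equiv1$ and we take the trivial representation.

Otherwise, take $Q_1,\dots,Q_s$ from Proposition 3.1.3. By Lemma 3.1.2,
$$\det Q_i(\gamma\omega)\le CP(\gamma\omega)=CP(\omega).$$
So Proposition 3.1.4 gives representations $\pi_1,\dots,\pi_s$ of dimension $k\le n$.

The linear form $\sum_i\operatorname{tr}Q_i$ is positive on $\mathcal C\setminus\{0\}$. Indeed, if it vanished at some nonzero $\xi\in\mathcal C$, then $Q_i(\xi)=0$ for all $i$. Then $P(\omega+t\xi)$ would be bounded for $t\ge0$, contrary to the second part of Lemma 3.1.2. This linear form is therefore comparable with the norm on $\mathcal C$, and (3.1) gives
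$$\|\gamma|_\Pi\|\asymp\sum_i\operatorname{tr}Q_i(\gamma\omega)\asymp\max_i\|\pi_i(\gamma)\|^2 .$$

Apply this to the powers of $\gamma^{-1}$, which acts on $V$ as $\gamma^*$. By the positivity property in Theorem 2.1.5,
$$\lambda_1(\gamma)=\max_i\operatorname{sr}\big(\pi_i(\gamma)^{-1}\big)^2 .$$
Replacing each $\pi_i$ by its dual completes the proof. ∎

## 4. Examples and applications

### 4.1. Actions in low dimension

We now prove Corollary 1.2.

**4.1.1. Automorphism groups.** We use the following results of Fujiki and Lieberman [Fu, Li].

- The stabilizer of a Kähler class in $\mathrm{Aut}(X)$ has finitely many connected components.
- The group $\mathrm{Aut}^0(X)$ is an extension of a compact complex torus by a linear algebraic group $\Lambda$.
- Every connected solvable algebraic subgroup of $\Lambda$ has a fixed point in $X$.
- If $\Lambda$ is nontrivial, then $X$ is uniruled.

**4.1.2. Reduction to $\Lambda$.** Assume (A) or (B), and suppose $n<n_{\mathbb C}(G)$. The representations in Theorem 1.1 are then trivial, so $\lambda_1\equiv1$. By Lemma 2.1.2 we have $V^u=0$.

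The image of $\Gamma$ in $\mathrm{GL}(V)$ thus has compact closure. This closure preserves the nef cone, and hence also its interior. Averaging gives an invariant Kähler class. So a finite index subgroup of $\Gamma$ maps into $\mathrm{Aut}^0(X)$. By (F1), a further finite index subgroup maps into $\Lambda$.

**4.1.3. Parts (1) and (2).** By Margulis' arithmeticity and superrigidity theorems [Ma, Chs. VIII, IX], the Zariski closure of a linear image of a higher rank lattice has semisimple identity component, and each of its simple factors has the Dynkin type of $G$. Together with §4.1.2, this proves (1).

For (2) we may assume $n<n_{\mathbb C}(G)$, since $v_{\mathbb C}(G)<n_{\mathbb C}(G)$. The image of $\Gamma$ is infinite, so (1) provides a complex simple group $S$ of the type of $G$ that acts nontrivially on $X$. A Borel subgroup of $S$ fixes some point $x$, so the orbit $Sx$ is a point or a flag variety.

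If $S$ fixed $x$, it would act trivially on $T_xX$, because $n<n_{\mathbb C}(G)$. By Cartan's linearization theorem, a maximal compact subgroup of $S$ would then act trivially on $X$, and so would $S$. Hence $Sx$ is a flag variety, and $n\ge v_{\mathbb C}(G)$. If equality holds, then $Sx$ is open and closed, so it equals $X$.

**4.1.4. Part (3).** Suppose that $K_X$ is pseudoeffective. Then $X$ is not uniruled, so $\Lambda$ is trivial. In higher rank, §4.1.2 shows that the action is finite whenever $n<n_{\mathbb C}(G)$.

In rank one we must check (B). By [FT2, §3.1], Tsuji's supercanonical measure is invariant under $\mathrm{Aut}(X)$. It has the form $e^\varphi\,dV$ with $\varphi$ quasi-plurisubharmonic, so it has full support. Thus §4.1.2 applies again. ∎

### 4.2. Sharpness

**4.2.1. Flag varieties.** The group $G$ acts on every flag variety of its type, with finite kernel. So every lattice attains the bound $v_{\mathbb C}(G)$.

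**4.2.2. Tori.** The group $G$ has a $\mathbb Q$-form that splits over $\mathbb Q(\sqrt{-1})$. Indeed, in a suitable Chevalley basis of $\mathfrak g\otimes\mathbb C$, the conjugation that defines $\mathfrak g$ has rational matrix entries.

A representation $\pi$ of dimension $N=n_{\mathbb C}(G)$ is then defined over $\mathbb Q(\sqrt{-1})$. An arithmetic lattice of this $\mathbb Q$-form preserves $\mathbb Z[\sqrt{-1}]^N$. It acts on the torus $(\mathbb C/\mathbb Z[\sqrt{-1}])^N$ with $\lambda_1(\gamma)=\operatorname{sr}(\pi(\gamma))^2$. So the bound $n_{\mathbb C}(G)$ in parts (1) and (3) cannot be raised. The groups $\mathrm{Sp}_{2m}(\mathbb Z)$ and $\mathrm{SU}(p,q;\mathbb Z[\sqrt{-1}])$ are explicit examples.

**4.2.3. Failure for real hyperbolic lattices.** The automorphism group of a general Enriques surface is a lattice in $\mathrm{O}(9,1)$ [BP]. It preserves a smooth volume form, and it contains elements of positive entropy. Here $n=2$ while $n_{\mathbb C}(G)=10$. So Theorem 1.1 does not extend to all simple Lie groups of rank one.
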